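\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\La}{\Lambda}
\newcommand{\sg}{\sigma}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\eul}{eul}
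\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Wall-crossing cobordisms, theta functions,\\
and Petrie's conjecture for tori of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection*{Homotopy projective spaces and their symmetries}

Let $M$ be a closed smooth manifold with integral cohomology ring
$\Z[x]/(x^{n+1})$, where $\deg x=2$. We call $M$ \emph{standard} if its total
Pontryagin class is $(1+x^2)^{n+1}$, like that of $\cp^n$. For each $n\ge3$,
surgery produces infinitely many manifolds which are homotopy equivalent to
$\cp^n$ and are not standard. \textbf{Petrie's conjecture} \cite{Pe1}, made in
1972, says that none of them admits a nontrivial smooth circle action.

The conjecture is known for $n\le4$ \cite{Dej,Ja}, for actions with at most
four fixed components (see \cite{Ma}), and in the presence of suitable stably
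complex structures \cite{Ha}. Without such restrictions, it has been proved
after replacing the circle by a torus of large rank $r$. Petrie treated the
case $r=n$ \cite{Pe2}. The \textbf{Dessai--Wilking theorem} \cite{DW} covers
the range $2n<8r-4$, so it needs a rank of about $n/4$. We know of no later
improvement of this linear bound.

\subsection*{The scope of this paper}

We address the question whether the amount of symmetry needed in Petrie's
conjecture must grow in proportion to the dimension. It need not. A rank
logarithmic in $n$ always suffices. When the fixed points are isolated, a rank
independent of $n$ suffices.

We do not prove the conjecture for circles. Our method starts at rank two, and
in that rank it gives only the partial statements 1 and 4 below.

\subsection*{The main result of this paper}

\begin{mainthm}
Suppose a torus of rank $r\ge2$ acts smoothly and effectively on $M$. Then $M$
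is standard in each of the following cases.
\begin{enumerate}
\item $(r+1)^2>n+1$.
\item $r\ge 9\log(n+1)$.
\item $r\ge30$ and the fixed points are isolated.
\item $p_1(M)=\kappa x^2$ with $\kappa>\frac56(n+1)$.
\end{enumerate}
\end{mainthm}

For every $r\ge2$, case 1 strictly contains the range of Dessai and Wilking.
Case 4 shows that, once a $2$-torus acts, $M$ is standard as soon as its first
Pontryagin class is.

\subsection*{Overview of the paper}

The Main Theorem is assembled from four results, related as follows (section
numbers are in parentheses).
\[
\begin{array}{ccccc}
\textit{Topology}&&\textit{Abelian varieties}&&\textit{Combinatorics}\\[1ex]
\begin{array}{c}\text{Theorem A (\ref{sec:polar}--\ref{sec:wall})}\\
\text{a theta function}\end{array}
&\Longrightarrow&
\begin{array}{c}\text{Theorem B (\ref{sec:weights}--\ref{sec:lattices})}\\
\text{an inequality}\end{array}
&\Longrightarrow&
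\begin{array}{c}\text{Theorem C (\ref{sec:count}): any action}\\
\text{Theorem D (\ref{sec:isolated}): isolated points}\end{array}
\end{array}
\]

Each fixed component of $M$ determines a polar part along a divisor in an
abelian variety. These polar parts also blow up along certain walls. Each wall
belongs to a subgroup $G$ of codimension one, and the torus acts on $M^G$
through a circle. If we cut the fixed set out of $M^G$ and divide by this
circle, we obtain a cobordism whose boundary is a union of weighted projective
bundles. The cobordism makes the singularities along the wall cancel. In rank
at least two, the polar parts then come from a single theta function $\Theta$.
This is Theorem~A.

Next we let the period lattice vary. The Weierstrass function $\sg$ satisfies
an identity relating a lattice to the three lattices which contain it with
index two. Unless a certain inequality of quadratic forms holds, $\Theta$
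inherits the identity, and this forces $M$ to be standard. That is Theorem~B.

The inequality says that a definite proportion of the weights of the
hyperplane bundle lie four or more to a line. Theorems~C and D show that this
cannot happen when the rank is large.

\subsection*{Relationship to other results}

The cobordism in the proof of Lemma~\ref{lem:cob} comes from
Martin's work on symplectic quotients \cite{Mar}, which also deals with one
wall at a time. His walls lie in the image
of a moment map. Ours lie in the complexified Lie algebra, and we have no
symplectic form.

The sign analysis on a wall is that of Bott and Taubes \cite{BT}. Moving a
wall into real position is Liu's device \cite{Liu}. The abelian variety is the
one familiar from equivariant elliptic cohomology (see \cite{Ro}). Elliptic
genera were first applied to Petrie's conjecture by Dessai, who obtained
$\kappa\le n+1$ for certain $\mathrm{Pin}(2)$-actions \cite{De}. Wiemeler
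showed that vanishing theorems of this kind hold whenever the rank exceeds the
second Betti number \cite{Wi}. Theorem~A is a geometric form of these ideas.
The basic divisibility properties in Lemma~\ref{lem:delta} go back to Petrie
\cite{Pe1}.

Comparing a divisor with its images under isogenies is a standard way to study
its torsion points (compare \cite{BS}). The random projection in
section~\ref{sec:count} and the second moment estimate in
section~\ref{sec:isolated} adapt arguments from the theory of
Sylvester--Gallai configurations \cite{DS,DSW}. To our knowledge Theorems~B, C
and D are new.

\subsection*{Notation and conventions}

The following remain fixed.
\begin{description}
\item[$M$] is as above, and is oriented by $x^n$.
\item[$T$] is a torus of rank $r\ge2$, acting smoothly and effectively on $M$.
We write $T=\lt/\Z^r$, so that weights are integral linear forms in $z\in\lt$.
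\item[$V$] $=\C\oplus\lt_\C=\C^{r+1}$ has coordinates $(x,z)$.
\item[$\La$] is a lattice in $\C$, and $\sg=\sg_\La$ is its Weierstrass sigma
function.
\item[$A$] $=V/\La^{r+1}$.
\end{description}
The letter $t$ runs over Chern roots of a complex bundle, or over one from
each pair $\pm t$ of Pontryagin roots of a real bundle. We write $\eul$ for
the equivariant Euler class. Logarithms are natural.

\section{The fixed point data, and a quadratic form}\label{sec:data}

This section collects standard facts about the action. Let $L$ be the line
bundle with $c_1(L)=x$. Since $\HH^1(M)=0$, the action lifts to $L$ \cite{HY}.
We fix a lift, and also write $x$ for the equivariant Chern class.

\begin{fact}[{\cite[VII.5]{Br}}]
Each component $F_i$ of $M^T$, $1\le i\le N$, has the integral cohomology ring
of some $\cp^{m_i-1}$, generated by $y=c_1(L|_{F_i})$. The weights $a_i$ of $T$
on $L|_{F_i}$ are distinct, and $\sum m_i=n+1$.
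\end{fact}

Put $y_i=x-a_i(z)$, a linear form on $V$. The ring $\HH_T^*(M;\Z)$ is free over
$\Z[z]$ on $1,x,\dots,x^n$, and restricts injectively to $M^T$. Hence
\[
\HH_T^*(M;\Z)=\Z[x,z]/(P),\qquad P=\prod_i y_i^{m_i},
\]
and $\int_M f$ is the sum of the residues of $f\,dx/P$.

Orient $F_i$ by $y^{m_i-1}$, and orient its normal bundle $\nu_i$ compatibly.
Choose complex structures on the weight summands of $\nu_i$. Its equivariant
Chern roots then have the form $w(z)+t$. Comparing the residue formula with
the localization formula gives
\begin{equation}\label{eq:euler}
\eul(\nu_i)=\epsilon_i\prod_{(w,t)}(w(z)+t)
=\prod_{j\ne i}y_j^{m_j}\Big|_{F_i},
\end{equation}
where $\epsilon_i=\pm1$ compares the complex orientation of $\nu_i$ with the
given one. The action is effective, so the weights $w$ at any $F_i$ span
$\lt^*$. In particular $n\ge r\ge2$. By \eqref{eq:euler} the differences
$a_i-a_j$ also span $\lt^*$.

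\begin{definition}
Since $\deg P\ge3$, the equivariant first Pontryagin class of $M$ is a
well-defined quadratic form $p(x,z)$. We set
\[
p_0=\sum_i m_iy_i^2,\qquad q=p_0-p .
\]
We write $\kappa$ and $c=n+1-\kappa$ for the coefficients of $x^2$ in $p$ and
$q$.
\end{definition}

Restriction to $F_i$ gives
\begin{equation}\label{eq:p}
p(y+a_i(z),z)=\sum_{(w,t)}(w(z)+t)^2+\sum_{TF_i}t^2 \pmod{y^{m_i}}.
\end{equation}
Thus $p$ is positive definite on the real hyperplane $y_i=0$, which has
dimension $r$.

Wu's formula gives $w_2(M)=(n+1)x$ modulo $2$. The congruence
$p_1\equiv w_2^2$ holds equivariantly, so $p$ is the square of a linear form
modulo $2$. Therefore $p$ and $q$ come from \emph{integral} symmetric bilinear
forms, and $\kappa\equiv n+1\pmod 2$.

\section{The polar part associated to a fixed component}\label{sec:polar}

We first recall how a quadratic form defines a line bundle on $A$. We then
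turn the fixed point data into polar parts for such a bundle.

\subsection{Prelude: theta functions of a given type}

Let $Q$ be an integral symmetric bilinear form on $\Z^{r+1}$. Write it as
$\sum\pm\alpha_k^2$ with integral linear forms $\alpha_k$. Let
$\omega_1,\omega_2$ be a basis of $\La$, with quasi-periods $\eta_1,\eta_2$.
Translation by $\gamma=\omega_1\gamma_1+\omega_2\gamma_2\in\La^{r+1}$
multiplies $\prod\sg(\alpha_k(u))^{\pm1}$, $u\in V$, by
\begin{equation}\label{eq:factor}
j^Q_\gamma(u)=(-1)^{Q(\gamma_1)+Q(\gamma_2)+Q(\gamma_1,\gamma_2)}
\exp Q\bigl(\eta_1\gamma_1+\eta_2\gamma_2,\;u+\tfrac12\gamma\bigr).
\end{equation}
This depends only on $Q$, and it defines a line bundle $\CL_Q$ on $A$. The
Hermitian form representing $c_1(\CL_Q)$ is $Q(u,\bar u)$ divided by the
covolume of $\La$.

\begin{fact}[{\cite[section 3.4]{BL}}]\label{fact:vanish}
If the Hermitian form of a line bundle on a complex torus has at least $k$
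negative eigenvalues, then its cohomology vanishes in degrees less than $k$.
\end{fact}

For example,
\[
\Delta_\La=\prod_i\sg(y_i)^{m_i}
\]
is a section of $\CL_{p_0}$. It vanishes to order $m_i$ on each hyperplane
$y_i=\lambda$ with $\lambda\in\La$. We call this hyperplane the
\textbf{sheet} $(i,\lambda)$.

\subsection{The polar parts}

\begin{definition}
We set
\[
\Phi_i(y,z)=\epsilon_i\,y^{-m_i}\prod_{TF_i}\frac{t}{\sg(t)}
\prod_{(w,t)}\frac1{\sg(w(z)+t)} .
\]
The products lie in $\HH^*(F_i;\C)=\C[y]/(y^{m_i})$, with coefficients
meromorphic in $z$. So $\Phi_i$ is a polynomial in $y^{-1}$ with no constant
term. Putting $y=y_i$, we regard it as a polar part along the sheet $(i,0)$.
\end{definition}

The translations which preserve this sheet are the
$\tilde\gamma=(a_i(\gamma),\gamma)$ with $\gamma\in\La^r$. Apply the
transformation law of $\sg$ to each factor of $\Phi_i$, and use \eqref{eq:p}
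and its derivative in $z$. The result is that $\tilde\gamma$ multiplies
$\Phi_i$ by $j^{-p}_{\tilde\gamma}$, up to terms regular in $y$. We may
therefore transport $\Phi_i$ to every sheet $(i,\lambda)$ by the factors
$j^{-p}$. This gives polar parts $\Phi_{i,\lambda}$, invariant under
$\La^{r+1}$, for a section of $\CL_{-p}$.

The coefficients of $\Phi_{i,\lambda}$ have poles in $z$. In the next section
we show that these cancel.

\section{Theorem A: crossing a wall, and the resulting theta function}
\label{sec:wall}

\begin{definition}
A \textbf{wall} is a hyperplane $v(z)=\zeta$ in $\lt_\C$, where $v$ is a
primitive weight and $\zeta\in\Q\La$. Two sheets \textbf{merge} over the wall
if they coincide above it. This is an equivalence relation, and each class
contains at most one sheet for each $i$.
\end{definition}

All poles of the coefficients of $\Phi_{i,\lambda}$ lie on walls.

\subsection{The cobordism, and an orientation}

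\begin{lemma}\label{lem:cob}
Let $S^1$ act on a closed oriented manifold $W$, and let
$\beta\in\HH^*_{S^1}(W;\C)$. Write $\HH^*(BS^1;\C)=\C[u]$. Then
$\sum_F\int_F\beta/\eul(\nu F)$, summed over the fixed components, contains no
negative powers of $u$.
\end{lemma}

\begin{proof}
We may assume that $W$ is connected and that the action is nontrivial. Let $k$
be the order of its kernel. Remove open tubular neighbourhoods of the $F$ and
divide by $S^1$. The result is a compact oriented orbifold, and its boundary
consists of the weighted projective bundles $S(\nu F)/S^1$. For $l\ge0$ the
class $u^l\beta$ descends to this orbifold, so its integral over the boundary
is zero. The weighted Segre class formula \cite[appendix B]{Mar} states that
\[
\int_{S(\nu F)/S^1}u^l\beta
=k\,\Res_{u=0}\int_F\frac{u^l\beta}{\eul(\nu F)}\,du .
\]
Summing over $F$ shows that the coefficient of $u^{-l-1}$ vanishes.
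\end{proof}

To apply this we need an orientation with prescribed signs. The proof of the
next lemma is in appendix~\ref{app:orient}.

\begin{lemma}\label{lem:orient}
Let $\xi\in\lt$, and let $W$ be a component of the fixed set of $\exp\xi$
which meets $M^T$. Along each $F_i\subset W$, give $W$ the local orientation
defined by $F_i$ and by the complex summands of $\nu_i$ with $w(\xi)\in\Z$.
Multiply it by
\[
\epsilon_i\,(-1)^{(n+1)\lfloor a_i(\xi)\rfloor+\sum_w\lfloor w(\xi)\rfloor},
\]
where $w$ runs over all weights of $\nu_i$, with multiplicity. These local
orientations extend to an orientation of $W$.
\end{lemma}

\subsection{The cancellation on a single wall}

\begin{proposition}\label{pr:wall}
Let $J$ be a class of sheets which merge over a wall, and let $f$ be an entire
function on $V$. Then
\[
I_f(z)=\sum_{(i,\lambda)\in J}\Res_{x=a_i(z)+\lambda}
f\,\Phi_{i,\lambda}\,dx
\]
has no pole along the wall.
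\end{proposition}

\begin{proof}
\emph{Step 1: putting the wall in real position.}
The construction depends on $\La$ but not on a basis of it, and it is
homogeneous under rescaling. We may therefore assume that $\La=\Z+\Z\tau$ and
that the wall is $v(z)=\zeta$ with $\zeta\in\Q$. Let $m$ be the order of
$\zeta$ modulo $\Z$, and put $\chi=mv$. Choose a real point $\xi$ of the wall
so generic that the only weights which are integral at $\xi$ are the multiples
of $\chi$. Then $g=\exp\xi$ topologically generates $G=\ker\chi$.

The sheets of $J$ pass through a common point $(x_0,\xi)$. Translating by an
element of $\La\times0$ only changes $f$, so we may assume $x_0\in[0,1)$. Then
$J$ consists of the sheets $(i,-\lfloor a_i(\xi)\rfloor)$ for which
$a_i(\xi)\equiv x_0\pmod\Z$.

Let $\theta(u)=e^{-\eta u^2/2}\sg(u)$, where $\eta$ is the quasi-period of
$1$. This function is odd, and $\theta(u+1)=-\theta(u)$. By \eqref{eq:p},
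replacing $\sg$ by $\theta$ multiplies all the polar parts by $e^{\eta p/2}$,
which we absorb into $f$. After this replacement, translation by $(1,0)$ acts
by the sign $(-1)^\kappa=(-1)^{n+1}$. Writing $z=\xi+z'$, the $i$-th term of
$I_f$ becomes
\begin{equation}\label{eq:term}
\epsilon_i(-1)^{(n+1)\lfloor a_i(\xi)\rfloor}\int_{F_i}
f\bigl(x_0+y+a_i(z'),\,\xi+z'\bigr)\prod_{TF_i}\frac t{\theta(t)}
\prod_{(w,t)}\frac1{\theta(w(\xi)+w(z')+t)} .
\end{equation}

\emph{Step 2: a class on the submanifold belonging to the wall.}
Let $W$ be the union of the components of $M^G$ which contain these $F_i$. On
each of them $g$ acts on $L$ by $e^{2\pi\sqrt{-1}\,x_0}$, so $W$ contains no
other $F_j$. Orient $W$ by Lemma~\ref{lem:orient}.

The normal bundle of $W$ is a sum of bundles $\nu_\varphi$,
$0<\varphi\le\frac12$, on which $g$ rotates through the angle $2\pi\varphi$.
For $\varphi<\frac12$ the bundle $\nu_\varphi$ is naturally complex. The
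function $\theta(\frac12+t)$ is even in $t$. Using equivariant roots, with
$z'$ as the equivariant parameter, we can therefore define
\[
\beta=f(x_0+x,\xi+z')\prod_{TW}\frac t{\theta(t)}
\prod_\varphi\prod_{\nu_\varphi}\frac1{\theta(\varphi+t)}
\]
in the completion of $\HH_T^*(W;\C)$. Now
\[
\theta(w(\xi)+t)=(-1)^{\lfloor w(\xi)\rfloor}\cdot
\begin{cases}
\theta(t)&\text{if }w(\xi)\in\Z,\\
\theta(\varphi\pm t)&\text{if }w(\xi)\equiv\pm\varphi\pmod\Z .
\end{cases}
\]
The signs collected in this way are those of Lemma~\ref{lem:orient}. Hence
\eqref{eq:term} equals $\int_{F_i}\beta/\eul(\nu_i^W)$, where $\nu_i^W$ is the
normal bundle of $F_i$ in $W$.

\emph{Step 3: applying the cobordism.}
The torus acts on $W$ through the circle $T/G$, whose equivariant parameter is
$u=\chi(z')$. Complete $u$ to linear coordinates on $\lt$. Then $\beta$ is a
power series in the other coordinates, with coefficients in the completion of
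$\HH^*_{T/G}(W;\C)$. Lemma~\ref{lem:cob} applies to each coefficient. It shows
that the Laurent expansion of $I_f$ at $\xi$ has no negative powers of $u$.
\end{proof}

\subsection{The theta function}

\begin{theoremA}
For each lattice $\La$ there is a unique holomorphic section
$\Theta=\Theta_\La$ of $\CL_q$ such that $\Theta/\Delta_\La$ has polar part
$\Phi_i$ along $y_i=0$, for every $i$. The Taylor series of $\Theta$ at the
origin represents the class
\begin{equation}\label{eq:taylor}
\prod_i\Bigl(\frac{\sg(y_i)}{y_i}\Bigr)^{m_i}\prod_{TM}\frac t{\sg(t)}
\end{equation}
in the completion of $\HH_T^*(M;\C)$. In particular $\Theta(0)=1$.
\end{theoremA}

\begin{proof}
Let $J$ be a class of sheets merging over a wall, and put
$R_J=\sum_J\Phi_{i,\lambda}$. At $x=\infty$ this rational function of $x$ has
the expansion $\sum_{l\ge0}I_{x^l}(z)\,x^{-l-1}$. By
Proposition~\ref{pr:wall}, the polynomial $R_J\prod_J(y_i-\lambda)^{m_i}$ has
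coefficients with no pole along the wall.

Given $(x_0,z_0)\in V$, let $R$ be the sum of the $\Phi_{i,\lambda}$ over the
sheets through this point. For any wall through $z_0$, these sheets form a
union of classes. So $\Delta_\La R$ has no polar divisor near $(x_0,z_0)$, and
it is holomorphic there. Two such local functions $R$ differ by a holomorphic
function where both are defined. They thus give a global section of
$\CL_q/\CL_{-p}$, where $\CL_{-p}$ is embedded in $\CL_q$ by multiplication by
$\Delta_\La$.

The form $-p$ has at least $r\ge2$ negative eigenvalues. By
Fact~\ref{fact:vanish}, $\HH^0(A,\CL_{-p})=\HH^1(A,\CL_{-p})=0$. The section
therefore lifts uniquely to a section $\Theta$ of $\CL_q$.

Finally, \eqref{eq:euler} shows that $\Delta_\La\Phi_i$ is the restriction of
\eqref{eq:taylor} to $F_i$. Since restriction to $M^T$ is injective, this
identifies the Taylor series.
\end{proof}

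\begin{corollary}\label{cor:c}
We have $c\ge0$. If $c=0$ then $M$ is standard.
\end{corollary}

\begin{proof}
The function $\Theta(x,0)$ is a nonzero section of a bundle of degree $c$ on
$\C/\La$, so $c\ge0$. If $c=0$ then it is periodic, by \eqref{eq:factor}, and
so it equals $1$. We have
$\log(\sg(u)/u)=-\sum_{k\ge2}G_{2k}(\La)u^{2k}/2k$, and no Eisenstein series
$G_{2k}$ vanishes identically. Putting $z=0$ in \eqref{eq:taylor} gives
$\sum_{TM}t^{2k}=(n+1)x^{2k}$ for all $k\ge2$. For $k=1$ this equation is the
hypothesis $c=0$. These power sums determine the Pontryagin classes, since
$\HH^*(M;\Z)$ has no torsion.
\end{proof}

\section{What the theta function says about the weights}\label{sec:weights}

Restricting $\Theta$ to a sheet gives
\begin{equation}\label{eq:restrict}
\Theta(a_i(z),z)=\epsilon_i\,
\frac{\prod_{j\ne i}\sg\bigl((a_i-a_j)(z)\bigr)^{m_j}}{\prod_w\sg(w(z))} .
\end{equation}
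We now read off the consequences of the fact that this is holomorphic.

\begin{definition}
Let $\ell\subset\lt^*$ be an affine line through $a_i$, with primitive
direction $v$. For $a_j\in\ell$ write $a_i-a_j=\pm d_{ij}v$, with
$d_{ij}\ge0$. For a weight $w$ of $\nu_i$ parallel to $\ell$, write
$w=\pm|w|v$. For $m\ge1$ we set
\[
\delta_{i,\ell}(m)=\sum_{\substack{a_j\in\ell,\ j\ne i\\ m\,\mid\,d_{ij}}}m_j
\;-\;\#\{w\parallel\ell: m\text{ divides }|w|\}.
\]
We call $\ell$ \textbf{rich} if it contains at least four of the points $a_j$.
\end{definition}

\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item If $\zeta$ has order $m$ in $\C/\La$, then \eqref{eq:restrict} vanishes
to order $\delta_{i,\ell}(m)$ along $v(z)=\zeta$. Hence
$\delta_{i,\ell}(m)\ge0$, and each $|w|$ divides some nonzero $d_{ij}$.
\item If $m$ is $1$ or a prime power, then $\delta_{i,\ell}(m)=0$. The numbers
$|w|$ and the nonzero $d_{ij}$, the latter repeated $m_j$ times, are equal in
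number and have the same product.
\item If $a_j\in\ell$, $m\mid d_{ij}$ and $\delta_{i,\ell}(m)>0$, then
$\delta_{j,\ell}(m)>0$.
\item If $\ell$ is not rich, then $\delta_{i,\ell}$ is identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is immediate from \eqref{eq:restrict}. For part 2, the equation
$\Theta(0)=1$ first gives $\delta_{i,\ell}(1)=0$ for every $\ell$. It then
gives $\sum\delta_{i,\ell}(b^k)\log b=0$, summed over all $\ell$ and all prime
powers $b^k$. Every term is nonnegative, so every term is zero. For part 3,
the points $(a_i(z),z)$ and $(a_j(z),z)$ have the same image in $A$ whenever
$v(z)=\zeta$.

Part 4 follows from parts 1 and 2 if $\ell$ contains at most two points.
Suppose it contains exactly three, $a_i,a_j,a_l$, and let
$h=\gcd(d_{ij},d_{il})$. By part 2, $h$ divides every $|w|$.

Assume first that $d_{ij},d_{il}>h$. Let $b$ be a prime dividing $d_{ij}/h$,
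and let $b^k$ be its exact power in $d_{ij}$. Precisely $m_j$ of the $|w|$ are
divisible by $b^k$, and none of these divides $d_{il}$. Similarly at least
$m_l$ of the $|w|$ do not divide $d_{ij}$. These two sets are disjoint, so
they account for all $m_j+m_l$ weights. The first set is thus independent of
$b$, and its members equal $d_{ij}$. Likewise the others equal $d_{il}$.

Assume instead that $d_{il}=h$. If $d_{ij}\le2h$, then every $|w|$ is $h$ or
$2h$, and part 2 determines how many there are of each. If $d_{ij}\ge3h$, then
$d_{ji},d_{jl}>h$, so $\delta_{j,\ell}=0$ by the previous case. Any $m$ with
$\delta_{i,\ell}(m)>0$ would divide $d_{ij}$, contradicting part 3.
\end{proof}

Let $J_2$ be Jordan's totient, the positive function with
$\sum_{m\mid d}J_2(m)=d^2$. We define the \textbf{defect} of $\ell$ at $a_i$ by
\begin{equation}\label{eq:defect}
e_{i,\ell}=\sum_{a_j\in\ell}m_jd_{ij}^2-\sum_{w\parallel\ell}|w|^2
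=\sum_mJ_2(m)\,\delta_{i,\ell}(m).
\end{equation}
By \eqref{eq:p} and Lemma~\ref{lem:delta},
\begin{equation}\label{eq:qi}
q(a_i(z),z)=\sum_{\ell\ni a_i\ \text{rich}}e_{i,\ell}\,v_\ell(z)^2 .
\end{equation}

\section{Theorem B: an identity between lattices, and an inequality}
\label{sec:lattices}

\begin{theoremB}
Either $M$ is standard, or the quadratic form $6q-p_0$ is positive
semidefinite on $\R^{r+1}$.
\end{theoremB}

The coefficient of $x^2$ in $6q-p_0$ is $5(n+1)-6\kappa$, so this gives case 4
of the Main Theorem. For the rest of the section we assume that $6q-p_0$ takes
a negative value. We shall prove that $c=0$.

\subsection{The identity}

Let $\La_1,\La_2,\La_3$ be the lattices which contain $\La$ with index two.
Their union is $\frac12\La$, and any two of them meet in $\La$. The
Weierstrass product formula therefore gives
\begin{equation}\label{eq:sigma}
\sg_{\La_1}\sg_{\La_2}\sg_{\La_3}=\sg_\La^2\,\sg_{\La/2}.
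\end{equation}

\begin{lemma}\label{lem:hecke}
For every lattice $\La$ we have
$\Theta_{\La_1}\Theta_{\La_2}\Theta_{\La_3}=\Theta_\La^2\,\Theta_{\La/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:sigma}, the two sides have the same factors of automorphy under
$\La^{r+1}$. They are thus sections of one line bundle on $A$. Its Hermitian
form is that of $\CL_{6q}$, since $2+2+2=1+1+4=6$.

Modulo $y_i^{m_i}$, each of the theta functions equals the corresponding
$\Delta\,\Phi_i$. This is a product of values of $\sg^{\pm1}$ and of factors
independent of the lattice. So \eqref{eq:sigma} shows that the two sides agree
to order $m_i$ along $y_i=0$. By periodicity they do so along every sheet.

Their difference is therefore divisible by $\Delta_\La$. The quotient is a
holomorphic section of a bundle with the Hermitian form of $\CL_{6q-p_0}$. It
vanishes by Fact~\ref{fact:vanish}.
\end{proof}

\subsection{The zeros of $\Theta$ lie on hyperplanes}

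Fix a lattice $\La$ without complex multiplication, and put $E=\C/\La$. For a
lattice $\La'\supset\La$, let $Z_{\La'}$ be the zero divisor of
$\Theta_{\La'}$, regarded as a divisor on $A=E^{r+1}$.

\begin{lemma}\label{lem:linear}
Each irreducible component $Y$ of $Z_\La$ has an equation
$\alpha\equiv\zeta\pmod\La$, where $\alpha$ is a primitive integral linear
form on $V$.
\end{lemma}

\begin{proof}
Suppose $Y\subset Z_{\La'}$. Lemma~\ref{lem:hecke}, applied to $\La'$, shows
that $Y\subset Z_{\La''}$ for some $\La''$ containing $\La'$ with index two.
So for every $k$ there is a lattice $\La^{(k)}$, containing $\La$ with index
$2^k$, such that $Y\subset Z_{\La^{(k)}}$.

Measure degrees with a fixed polarization of $A$. Then
$\deg Z_{\La^{(k)}}=2^k\deg Z_\La$. This divisor is invariant under the group
$\Gamma_k=(\La^{(k)}/\La)^{r+1}$, which has order $2^{k(r+1)}$. Hence $Y$ has
$O(2^k)$ distinct translates under $\Gamma_k$. The stabilizer of $Y$ thus
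contains at least a fixed positive multiple of $2^{kr}$ elements of
$\Gamma_k$.

That stabilizer is a finite extension of an abelian subvariety $B$. Since $E$
has no complex multiplication, $B=E\otimes S$ for a primitive sublattice
$S\subset\Z^{r+1}$. So $B$ contains exactly $2^{k\dim B}$ elements of
$\Gamma_k$. Letting $k\to\infty$ gives $\dim B\ge r$, and $Y$ is a translate
of $B$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose $c>0$. Then $\Theta(x,0)$ has a zero. Let $\alpha\equiv\zeta$ be a
component of $Z_\La$ through this zero. Since $\Theta(0)=1$, we have
$\zeta\notin\La$, and $\alpha$ involves $x$. We may write $\alpha=\mu x-b(z)$
with $\mu\ge1$.

Put $b_i=\mu a_i-b$, and consider an index $i$ with $b_i\ne0$. Write
$b_i=kv$, with $v$ primitive and $k\ge1$. The function \eqref{eq:restrict}
vanishes along $v(z)=\zeta'$ whenever $k\zeta'\equiv\zeta$. In particular
$\zeta$ has finite order $m\ge2$ in $E$. If $m$ were a power of a prime, we
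could choose $\zeta'$ with order a power of that prime. This is excluded by
part 2 of Lemma~\ref{lem:delta}. Hence $m\ge6$.

We can also choose $\zeta'$ of order $mk$. By part 1 of the lemma, some
$a_i-a_j$ is then a nonzero integer multiple of $mb_i$.

Now take any nonzero $z\in\lt$, and let $D=\max_{i,j}(a_i-a_j)(z)$, which is
positive. We have shown that $|b_i(z)|\le D/6$ for every $i$. But
$b_i-b_j=\mu(a_i-a_j)$, so $D\le\mu D\le D/3$. This contradiction shows that
$c=0$, and Corollary~\ref{cor:c} completes the proof.
\end{proof}

\section{Theorem C: counting the fixed components}\label{sec:count}

We first restate the inequality as a property of a configuration of vectors.
We then project the configuration along a flag, one dimension at a time.

\begin{definition}
A \textbf{configuration of rank $\rho$} is a finite set of nonzero, pairwise
nonparallel vectors $u_i$ spanning a real vector space $U$ of dimension
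$\rho+1$. Let $\CR_i$ be the set of $j\ne i$ for which the plane spanned by
$u_i,u_j$ contains at least four of the vectors. The configuration is
\textbf{crowded} if, for every $i$ and every $\phi\in U^*$ with
$\phi(u_i)=0$,
\begin{equation}\label{eq:crowded}
\sum_{j\in\CR_i}\phi(u_j)^2\ \ge\ \frac16\sum_j\phi(u_j)^2 .
\end{equation}
\end{definition}

Suppose $M$ is not standard. Restrict Theorem~B to the hyperplane $y_i=0$, and
use \eqref{eq:qi} and the bound $e_{i,\ell}\le\sum_{a_j\in\ell}m_jd_{ij}^2$.
This shows that the linear forms $u_i=\sqrt{m_i}\,y_i$ make up a crowded
configuration of rank $r$.

\begin{lemma}\label{lem:crowded}
A crowded configuration of rank $\rho$ has $N\ge(\rho+1)^2$ vectors. If
$\rho\ge1$, then also $N>e^{\rho/9}$.
\end{lemma}

\begin{proof}
We use induction on $\rho$, the case $\rho=0$ being trivial. Choose $k$,
discard $u_k$, and project the other vectors to $U/\R u_k$. Replace each
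family of parallel images by one vector whose square is the sum of their
squares.

The new configuration is crowded. Indeed, suppose that $\phi$ vanishes on
$u_k$ and on $u_i$, where $i\ne k$, and that $j\in\CR_i$ has
$\phi(u_j)\ne0$. The plane of $u_i,u_j$ does not contain $u_k$. It therefore
projects isomorphically, and still contains four nonparallel vectors. So
\eqref{eq:crowded} is inherited.

The new configuration has rank $\rho-1$. Its size is
\[
N_k=\sum_{i\ne k}\frac1{n_{ik}-1},
\]
where $n_{ik}$ is the number of vectors in the plane of $u_i,u_k$.

By \eqref{eq:crowded}, the planes through $u_k$ which contain at least four
vectors span $U$. There are thus at least $\rho$ of them, and
$N\ge N_k+1+2\rho$. This proves the first bound. It also proves the second for
$\rho\le18$.

For $\rho\ge19$, give $U$ the inner product in which $\sum u_j\otimes u_j$ is
the identity. Then $\sum|u_j|^2=\rho+1$. Summing \eqref{eq:crowded} over an
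orthonormal basis of $u_i^\perp$ gives $\sum_{j\in\CR_i}|u_j|^2\ge\rho/6$.
Choose $k$ at random, with probability $|u_k|^2/(\rho+1)$. Each $i$
contributes at most $1$ to $N_k$, and at most $\frac13$ when $k\in\CR_i$. So
for some $k$,
\[
N_k\le N\Bigl(1-\frac23\cdot\frac{\rho}{6(\rho+1)}\Bigr)
=N\,\frac{8\rho+9}{9\rho+9}.
\]
For $\rho\ge19$ we have $(9\rho+9)/(8\rho+9)\ge180/161>e^{1/9}$, which
completes the induction.
\end{proof}

We have proved the following. Since $N\le n+1$, it contains cases 1 and 2 of
the Main Theorem.

\begin{theoremC}
If $M$ is not standard, then the number $N$ of components of $M^T$ satisfies
$N\ge(r+1)^2$ and $N>e^{r/9}$.
\end{theoremC}

\begin{remark}
Crowded configurations exist in every rank. Take the nonzero vectors with
entries in $\{0,\pm1\}$, up to sign, and multiply the coordinate vectors by a
large constant. To obtain a bound independent of $n$ we must therefore use
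more of Lemma~\ref{lem:delta}.
\end{remark}

\section{Theorem D: isolated fixed points}\label{sec:isolated}

Throughout this section all $m_i$ equal $1$.

\begin{theoremD}
If the fixed points are isolated and $M$ is not standard, then $r<30$.
\end{theoremD}

\subsection{An estimate on a single line}

\begin{lemma}\label{lem:line}
Let $\ell$ be a rich line. Choose any affine coordinate $s$ on it, taking the
value $s_i$ at $a_i$. Let $\lambda>0$ be the constant with
$|s_i-s_j|=\lambda d_{ij}$, and put $E_i=\lambda^2e_{i,\ell}$. Then, with all
indices running over the points of $\ell$,
\[
\sum_iE_i\ \le\ 5B,\qquad\text{where}\quad B=\sum_{i\ne l}(1+s_is_l)^2 .
\]
\end{lemma}

\begin{proof}
Let $K\ge4$ be the number of points, and put $S_d=\sum s_i^d$. Let $j$ be an
index for which $s_j^2$ is largest.

\emph{Case 1: $s_j^2\le\frac45S_2$.}
By \eqref{eq:defect},
\[
\sum_iE_i\le D:=\sum_{i,l}(s_i-s_l)^2=2KS_2-2S_1^2 .
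\]
If $s_j^2\le\frac12S_2$, then $S_4\le\frac12S_2^2$. Otherwise
$S_4\le s_j^4+(S_2-s_j^2)^2\le\frac{17}{25}S_2^2$. In both cases
$S_2^2-S_4\ge\frac8{25}S_2^2$. We also have $2(S_1^2-S_2)\ge-D/K$ and
$S_2\ge D/2K$. Therefore
\begin{align*}
B&=K(K-1)+(S_2^2-S_4)+2(S_1^2-S_2)\\
&\ge2\sqrt{\tfrac8{25}K(K-1)}\;S_2-\frac DK
\ \ge\ D\Bigl(\sqrt{\tfrac8{25}\cdot\tfrac34}-\tfrac14\Bigr)\ \ge\ \frac D5 .
\end{align*}

\emph{Case 2: $s_j^2>\frac45S_2$.}
Put $k=K-1\ge3$ and $S=S_2-s_j^2$, so that $s_j^2>4S$. For $l\ne j$, the
numbers $Y_l=1-s_l/s_j=\lambda d_{jl}/|s_j|$ are at least $\frac12$.

By part 2 of Lemma~\ref{lem:delta}, the $k$ numbers $\lambda|w|/|s_j|$ at $a_j$
have the same product as the $Y_l$. Apply the inequality $Y^2\ge1+2\log Y$ to
each of them. Since $Y^2-1-2\log Y\le3(Y-1)^2$ for $Y\ge\frac12$, we get
\[
E_j\le s_j^2\sum_{l\ne j}\bigl(Y_l^2-1-2\log Y_l\bigr)\le3S .
\]
For $i\ne j$, part 3 of the same lemma gives
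\[
\delta_{i,\ell}(m)\le\#\{l\ne i,j:\ m\mid d_{il}\}+\delta_{j,\ell}(m).
\]
By \eqref{eq:defect}, it follows that $E_i\le\sum_{l\ne j}(s_i-s_l)^2+E_j$.
Hence
\[
\sum_iE_i\le2kS+3KS=(5k+3)S .
\]

It remains to prove that $B\ge(k+\frac35)S$. The terms of $B$ which do not
involve $j$ sum to at least $k(k-1)-2S$. Write $X_+=\max(X,0)$. By the
triangle inequality, the other terms sum to at least
\[
2\bigl(|s_j|\sqrt S-\sqrt k\bigr)_+^2\ \ge\ 2X_+^2,
\qquad X=2S-\sqrt k .
\]
Put $k'=k+\frac{13}5$. Then
\[
B-(k+\tfrac35)S\ \ge\ k(k-1)-\tfrac12k'\sqrt k+2X_+^2-\tfrac12k'X
\ \ge\ k(k-1)-\tfrac12k'\sqrt k-\tfrac1{32}k'^2 .
\]
For $k=3$ the right side exceeds $6-4.85-0.98>0$. For $k\ge4$ we have
$k'\le1.65k$ and $\sqrt k\le k/2$, so it is at least $k(k-1)-k^2/2>0$.
\end{proof}

\subsection{Summing over the lines}

\begin{proof}[Proof of Theorem D]
Let $U$ be the space of real linear forms in $(x,z)$. Give it the inner
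product in which $\sum y_i\otimes y_i$ is the identity. Then
\begin{equation}\label{eq:budget}
\sum_{i,l}\langle y_i,y_l\rangle^2=r+1,\qquad
\sum_{i,l}|y_i\wedge y_l|^2=r(r+1).
\end{equation}
For $u\in U$, the restriction of $u^2$ to the hyperplane $y_i=0$ has trace
$|y_i\wedge u|^2/|y_i|^2$. Restrict the inequality $6q\ge p_0$ to this
hyperplane and take the trace. Multiply by $|y_i|^2$ and sum over $i$. By
\eqref{eq:qi} and \eqref{eq:budget}, the result is
\begin{equation}\label{eq:trace}
\frac{r(r+1)}6\ \le\ \sum_{\ell\ \text{rich}}\ \sum_{a_i\in\ell}
e_{i,\ell}\,|y_i\wedge v_\ell|^2 .
\end{equation}

For a given $\ell$, the vectors $y_i$ with $a_i\in\ell$ lie on an affine line
in $U$ which misses the origin. Write $y_i=h(f_1+s_if_2)$, where $f_1,f_2$ are
orthonormal and $h>0$. The $s_i$ are the values of an affine coordinate on
$\ell$. In the notation of Lemma~\ref{lem:line}, $v_\ell=\pm h\lambda f_2$, so
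\[
e_{i,\ell}\,|y_i\wedge v_\ell|^2=h^4E_i,\qquad
\langle y_i,y_l\rangle^2=h^4(1+s_is_l)^2 .
\]
Two distinct points lie on only one line. The lemma therefore bounds the right
side of \eqref{eq:trace} by $5\sum_{i\ne l}\langle y_i,y_l\rangle^2$. By
\eqref{eq:budget} this is less than $5(r+1)$. Hence $r<30$.
\end{proof}

This is case 3 of the Main Theorem, whose proof is now complete.

\appendix
\section{The signs on a wall}\label{app:orient}

\begin{proof}[Proof of Lemma~\ref{lem:orient}]
The oriented bundle $\mathcal E=TM\oplus L^{\oplus(n+1)}$ has $w_2=0$. Give it
an invariant metric and a spin structure. The flow of $\xi$ on the frame
bundle lifts to the spin structure. Over $W$, the time-one map of the lifted
flow preserves each fibre. It is thus a continuous section $\tilde g$ of the
bundle of spin groups inside the Clifford bundle of $\mathcal E|_W$.

Write $\mathcal E|_W=\mathcal E_0\oplus\mathcal E_1$, where $\mathcal E_0$ is
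the subbundle fixed by $g=\exp\xi$. It is either $TW$ or
$TW\oplus L^{\oplus(n+1)}$. At each point of $W$, the bundle $\mathcal E_1$
splits into planes which $g$ rotates through angles $2\pi\varphi$ with
$\varphi\notin\Z$. Up to sign, $\tilde g$ is the product of the elements
$\cos\pi\varphi+\sin\pi\varphi\;ee'$, where $e,e'$ is an orthonormal basis of
such a plane. Its component in the top exterior power of $\mathcal E_1$ is
therefore nowhere zero, and it orients $\mathcal E_1$. (If $\mathcal E_1=0$,
this component is a constant sign.) Together with the orientation of
$\mathcal E$, this orients $\mathcal E_0$, and hence $W$.

At a point of $F_i$, the fibre of $\mathcal E$ is the sum of $TF_i$ and of
complex lines. Their weights $\alpha$ are the weights $w$, together with
$n+1$ copies of $a_i$. The flow preserves this fibre at all times, so
\[
\tilde g=\prod_\alpha
\bigl(\cos\pi\alpha(\xi)+\sin\pi\alpha(\xi)\;e_\alpha e'_\alpha\bigr),
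\]
where $e_\alpha,e'_\alpha$ is a positive orthonormal basis of the line of
weight $\alpha$. A factor with $\alpha(\xi)\in\Z$ equals
$(-1)^{\alpha(\xi)}$. In every other factor the sine has sign
$(-1)^{\lfloor\alpha(\xi)\rfloor}$. Our orientation of $\mathcal E_1$ is
therefore its complex orientation multiplied by
$(-1)^{\sum\lfloor\alpha(\xi)\rfloor}$.

The orientation of $\mathcal E$ is $\epsilon_i$ times the one defined by $F_i$
and all the complex lines. Every summand has even rank, so their order does
not matter. The orientation of $W$ along $F_i$ is thus the one stated.
\end{proof}

\end{document}
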